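\documentclass[journal]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\two}{\{0,1\}}
\newcommand{\ab}{\bar{a}}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\E}{\mathbb{E}}

\begin{document}
\title{The rate of binary deletion codes\\ near the zero-rate threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Codes for substitutions or erasures can come within $\epsilon$ of their zero-rate threshold at a rate that is polynomial in $\epsilon$.
We show that deletion codes obey a different law and determine it.
If $R(\delta)$ is the best rate of binary codes correcting a fraction $\delta$ of worst-case deletions, then $R(\sqrt2-1-\epsilon)=2^{-\Theta(1/\epsilon)}$.
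Equivalently, the largest fraction of deletions that can be corrected at a small rate $\rho$ is $\sqrt2-1-\Theta(1/\log(1/\rho))$.
For the upper bound, we replace short balanced substrings by wildcards and then bound the remaining advantage of a common subsequence from below by an inner product.
For the lower bound, we give a three-level concatenation that improves the rate of the codes of Bukh, Guruswami, and H{\aa}stad.
\end{abstract}

\section{Introduction}
Binary codes of low rate for substitution errors are well understood.
The Plotkin bound shows that the rate must vanish when the fraction of errors reaches $1/4$.
At the fraction $1/4-\epsilon$, the Gilbert-Varshamov bound gives rate $\Omega(\epsilon^2)$ and the linear programming bound gives rate $O(\epsilon^2\log(1/\epsilon))$ \cite{mrrw}.
Thus we know both where the rate becomes zero and roughly how fast it gets there.

Deletion errors are much less symmetric, and both questions are harder.
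Let $R(\delta)$ be the best asymptotic rate of binary codes that correct a fraction $\delta$ of deletions.
The study of these codes goes back to Levenshtein \cite{lev} and Ullman \cite{ullman}.
Kulkarni and Kiyavash obtained upper bounds from fractional coverings \cite{kk}, and Cullina and Kiyavash placed that method in a general theory of sphere-packing and sphere-covering bounds \cite{ck}.
Yasunaga proved upper bounds of Elias and linear programming type \cite{yas}.

Kash et al. asked for the point at which $R$ vanishes \cite{kmtu}.
Bukh, Guruswami, and H{\aa}stad showed that $R(\delta)>0$ for $\delta<\sqrt2-1$ \cite{bgh}.
Their concatenation theorem, applied to a random outer code, gives rate $2^{-O(\epsilon^{-2}\log(1/\epsilon))}$ at $\delta=\sqrt2-1-\epsilon$.
In the other direction, Guruswami, He, and Li showed that $R(\delta)=0$ for $\delta\ge 1/2-10^{-40}$ \cite{ghl}.
These results do not say whether the very small rate of the known codes is a defect of the construction or a property of the channel.

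In this paper, we show that an exponentially small rate is forced by the channel, and we find the order of the exponent:
\begin{equation*}
R(\sqrt2-1-\epsilon)=2^{-\Theta(1/\epsilon)}.
\end{equation*}
The upper bound implies in particular that the zero-rate threshold is $\sqrt2-1$.
The reason for the exponential law is that a code of rate $\rho$ has only $O(\log(1/\rho))$ dyadic scales on which its codewords can differ.
Wherever two codewords oscillate on the same scale, a common subsequence gains an advantage.
We show that this advantage is always $\Omega(1/\log(1/\rho))$ per symbol, and that a suitable code concedes no more.

Several of our tools come from earlier work.
Selecting two codewords with the same statistics, aligning them with a random shift, and switching symbols in patches where both are rich in the other symbol are all ideas used in \cite{ghl}.
Regularity lemmas for strings are due to Axenovich, Person, and Puzynina \cite{app}.
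Strings oscillating on different scales were used in \cite{bm,bgh}, and our inner code is the ``dirty'' code of \cite{bgh} with more closely spaced scales.
Our main contributions are a lossless matching lemma (Lemma~\ref{lem:match}), an inner product that collects the advantage from all scales at once (Lemma~\ref{lem:feature}), and a $K$-ary code with common subsequences of relative length $O(1/K)$ and rate $2^{-O(K)}$ (Lemma~\ref{lem:kary}).

In Section~\ref{sec:results}, we state the results.
In Section~\ref{sec:parses}, we introduce parses and prove the matching lemma.
In Section~\ref{sec:inner}, we construct the inner product.
In Section~\ref{sec:upper}, we prove the upper bound.
In Section~\ref{sec:lower}, we prove the lower bound.

\section{Deletion Codes and Common Subsequences}
\label{sec:results}
\subsection{Notation}
Let $[n]=\{0,1,\ldots,n-1\}$ and let $\one$ be the all-ones vector.
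Logarithms are to base 2.
For $a\in\two$, let $\ab=1-a$.
The length of a string $x$ is $|x|$.
A \emph{substring} consists of consecutive symbols, while a \emph{subsequence} need not.
Let $x(i,j]$ be the substring in positions $i+1,\ldots,j$.
Let $\LCS(x,y)$ be the length of a longest common subsequence of $x$ and $y$.
We regard a common subsequence as a list of matched pairs of positions.
Let $x^{(m)}$ be the result of repeating each symbol of $x$ exactly $m$ times.

\begin{lemma}
\label{lem:stretch}
For strings over any alphabet, $\LCS(x^{(m)},y^{(m)})\le m\LCS(x,y)$.
\end{lemma}
\begin{IEEEproof}
Keep every $m$th matched pair, starting with the first.
These pairs come from distinct positions of $x$ and from distinct positions of $y$.
\end{IEEEproof}

\subsection{The rate function}
A set $C\subseteq\two^n$ corrects $s$ deletions if and only if $\LCS(x,y)<n-s$ for all distinct $x,y\in C$.
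The same codes correct any combination of $s$ insertions and deletions \cite{lev}.

\begin{definition}
Let $D(n,s)$ be the size of a largest such set, and let
\begin{equation*}
R(\delta)=\limsup_{n\to\infty}\frac1n\log D(n,\lfloor\delta n\rfloor).
\end{equation*}
\end{definition}
Let $\delta^*=\sqrt2-1$ and $\omega^*=1-1/\sqrt2$, so that $1-\delta^*=2\omega^*$.

\begin{theorem}
\label{thm:main}
There are constants $c_1,c_2>0$ such that for all sufficiently small $\epsilon>0$,
\begin{equation*}
2^{-c_2/\epsilon}\le R(\delta^*-\epsilon)\le 2^{-c_1/\epsilon}.
\end{equation*}
For $\delta\ge\delta^*$, $R(\delta)=0$.
\end{theorem}

We prove the two bounds in the following forms.
The constants have not been optimized.

\begin{theorem}
\label{thm:upper}
For every sufficiently large power of two $H$,
\begin{equation*}
R\left(\delta^*-\frac{2^{-19}}{\log H}\right)\le\frac{2\log H}{H}.
\end{equation*}
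\end{theorem}

\begin{theorem}
\label{thm:lower}
For every sufficiently large integer $K$,
\begin{equation*}
R\left(\delta^*-\frac{5\cdot10^6}{K}\right)\ge 2^{-5K}.
\end{equation*}
\end{theorem}

Because $R$ is nonincreasing, Theorem~\ref{thm:main} follows by taking $\log H=\lfloor 2^{-19}/\epsilon\rfloor$ and $K=\lceil 5\cdot10^6/\epsilon\rceil$.

\subsection{Comparison with sphere-packing}
Let $A$ be the channel that deletes $\lfloor\delta n\rfloor$ symbols.
The best sphere-packing bound for $A$ is its fractional packing number $p^*(A)$ \cite{ck}.
For every $\delta<1/2$, there are codes $C$ of positive rate such that each output of $A$ can be produced from at most a constant number $L$ of codewords \cite{gw}.
Putting weight $1/L$ on each codeword gives a fractional packing, so $p^*(A)\ge|C|/L$.
Consequently, no sphere-packing bound for this channel can prove Theorem~\ref{thm:upper}.
We work directly with pairs of codewords.

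\section{Parses and Matchings}
\label{sec:parses}
\subsection{Parses}
A binary string is \emph{balanced} if it has equally many zeros and ones.
A \emph{block} is a nonempty balanced string with no nonempty balanced proper prefix.
Its \emph{width} is half of its length.
Every balanced string is a concatenation of blocks.
If a block begins with $a$, then it ends with $\ab$, and its $i$th $a$ precedes its $i$th $\ab$ for every $i$.

\begin{definition}
An \emph{$h$-parse} of $x$ is a factorization of $x$ into \emph{pieces}, each of which is either a block of width at most $h$ or one symbol, called a \emph{single}.
Its \emph{weight} is the total width of its blocks.
Let $W_h(x)$ be the largest weight of an $h$-parse of $x$.
\end{definition}

A block of width $k$ can supply either $k$ zeros or $k$ ones, so we treat it as $k$ wildcards.
Give each single one \emph{slot} and give each block of width $k$ a sequence of $k$ \emph{wild} slots.
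Number the slots $1,\ldots,N$ from left to right.
For example, the parse $1\,|\,0011\,|\,1\,|\,01$ has the five slots $1{*}{*}1{*}$.

For $0\le t\le N$, \emph{gap} $t$ is the place between slots $t$ and $t+1$.
A gap is a \emph{boundary} if it does not lie inside a block.
It is \emph{$a$-open} if it is a boundary or lies inside a block that begins with $a$.

\begin{definition}
An $h$-parse is \emph{proper} if the following holds whenever a slot $r$ contains a single $\ab$.
None of the slots $r-h,\ldots,r-1$ contains a single $a$, and all of the gaps $r-h,\ldots,r-1$ that exist are $a$-open.
\end{definition}

\begin{lemma}
\label{lem:parse}
Let $x$ be a binary string.
\begin{enumerate}
\item There is a proper $h$-parse of $x$ of weight $W_h(x)$.
\item If $|x|\le2h$, then $W_h(x)$ is the number of occurrences of the less frequent symbol of $x$.
\item $W_{h+1}(x)-W_h(x)$ is at most the number of runs of $x$.
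\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Among the $h$-parses of largest weight, take one that minimizes the sum of the positions in $x$ of the singles.
We claim that if slot $r$ contains a single $\ab$, then every piece whose last slot is among $r-h,\ldots,r-1$ ends with $\ab$.
This implies that the parse is proper.

Suppose that the claim fails, and take an offending piece $P$ and single that are as close together as possible.
A single of either symbol between them would give a closer offending pair.
Thus only blocks lie between them, and their total width is at most $h-1$.
The final $a$ of $P$, these blocks, and the single $\ab$ form a balanced string of length at most $2h$.
Factor this string into blocks.
If $P$ was a single, the weight has increased.
Otherwise $P=\ab P'a$ with $P'$ balanced.
Factor $P'$ into blocks and make the initial $\ab$ a single.
The weight is unchanged and one single has moved to the left.
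Both cases contradict the choice of the parse.

In a proper parse, consecutive singles with different symbols are separated by at least $h$ wild slots.
This cannot happen when $|x|\le2h$, so all singles are then equal, which proves the second statement.

For the third statement, take an optimal $(h+1)$-parse.
In each block of width $h+1$, make the two end symbols singles and factor the rest into blocks.
Each of these blocks loses one unit of weight, and each contains a change of symbol.
\end{IEEEproof}

For a gap $t$ and a symbol $a$, we define a position $p_a(t)$ in $x$.
If $t$ is a boundary, $p_a(t)$ is the total length of the pieces before it.
Otherwise slot $t$ is the $i$th slot of some block, and $p_a(t)$ is the position of the $i$th $a$ of that block.
The following properties are immediate.
\begin{enumerate}
\item[(P1)] $p_a(t)$ is nondecreasing in $t$.
\item[(P2)] Unless slot $t$ contains a single $\ab$, the substring $x(p_a(t-1),p_a(t)]$ contains exactly one $a$.
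\item[(P3)] If gap $t$ is $a$-open, then $p_a(t)\le p_{\ab}(t)$.
\end{enumerate}
Thus a subsequence can switch from using $a$ to using $\ab$ at any $a$-open gap.

\subsection{Windows}
We next identify places where a matching can be modified locally.
Let $h\ge2$ and let $d=2^k$ be the power of two with $h/4<d\le h/2$.

\begin{definition}
Fix a proper $h$-parse of $x$ with $N$ slots.
For $1\le r\le N-d$, \emph{window} $r$ consists of slots $r+1,\ldots,r+d$.
Suppose that there is a single at or before slot $r$ and that the last such single is $a$.
\begin{itemize}
\item The window has \emph{type} $(a,a)$ if none of the slots $r+1,\ldots,r+d+h$ contains a single $\ab$.
\item It has type $(a,\ab)$ if the first single after slot $r$ is $\ab$ and lies in one of the slots $r+d+1,\ldots,r+h$.
\end{itemize}
All other windows have no type.
The \emph{content} of a window of type $(a,b)$ is $x[r]=x(p_a(r),p_b(r+d)]$.
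\end{definition}

By (P2), the content of a window of type $(a,a)$ has exactly $d$ copies of $a$.
In a window of type $(a,\ab)$, all slots are wild and gaps $r,\ldots,r+d$ are $a$-open.
By (P2) and (P3), its content has at least $d$ copies of each symbol.

\subsection{The matching lemma}
Fix proper $h$-parses of $x$ and $y$ and an integer shift $s$.
At \emph{time} $t$, we pair slot $t$ of $x$ with slot $t+s$ of $y$.
A time is \emph{compatible} if both slots exist and they are not singles with different symbols.

\begin{lemma}
\label{lem:match}
Let $T$ be the number of compatible times.
Let $\mathcal R$ be a set of integers, any two of which differ by at least $h$.
Suppose that for each $r\in\mathcal R$, window $r$ of $x$ and window $r+s$ of $y$ have the same type.
Then
\begin{equation*}
\LCS(x,y)\ge T+\sum_{r\in\mathcal R}\bigl(\LCS(x[r],y[r+s])-d\bigr).
\end{equation*}
\end{lemma}
\begin{IEEEproof}
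Renumber the slots of $y$ so that $s=0$.
Extend both parses to all integer times with empty wild slots, each forming its own piece.
The parses remain proper.
A time is \emph{forced to $a$} if one of its slots contains a single $a$ and the other does not contain a single $\ab$.

Suppose that $t_1<t_2$ are consecutive forced times, with $t_1$ forced to $a$ and $t_2$ forced to $\ab$.
We claim that there is a gap $g$ that is $a$-open in both parses and satisfies
\begin{equation}
\max(t_1,t_2-h)\le g\le t_2-1.\label{eq:gap}
\end{equation}
By symmetry, assume that $x$ has a single at time $t_2$.
Let $g+1$ be the first slot of the piece of $y$ that contains slot $t_2$.
Then $g$ is a boundary in $y$.
Also $t_2-h\le g\le t_2-1$, so $g$ is $a$-open in $x$.
At times $g+1,\ldots,t_2-1$, the slot of $y$ is wild and the slot of $x$ does not contain a single $a$.
Thus $t_1\le g$, which proves the claim.

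Choose one such gap for each such pair $t_1,t_2$.
These choices determine a \emph{mode} $m(t)\in\two$ that takes the forced value at every forced time and changes only at the chosen gaps.
If no time is forced, let $m$ be constant.

We now adapt the choices to $\mathcal R$.
Let $r\in\mathcal R$ have type $(a,b)$.
Let $t_1\le r$ be the last time at which either string has a single.
Every single at time $t_1$ is $a$, so $t_1$ is forced to $a$.
If $b=a$, then none of the times $r+1,\ldots,r+d+h$ is forced to $\ab$.
By \eqref{eq:gap}, the mode is $a$ throughout the window, however the gaps are chosen.
If $b=\ab$, then the next forced time $t_2$ is forced to $\ab$ and $r+d<t_2\le r+h$.
The gap $g=r+d$ is $a$-open in both parses and satisfies \eqref{eq:gap}, and we choose it.
Because $t_2-h\le r<t_2$, no other element of $\mathcal R$ prescribes a gap for the same $t_2$.

For each time $t$, consider the substring
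\begin{equation*}
x(p_{m(t)}(t-1),\,p_{m(t)}(t)]
\end{equation*}
and the corresponding substring of $y$.
By (P1) and (P3), in each string these substrings are disjoint and appear in order of time.
If $t$ is compatible, then by (P2) both contain the symbol $m(t)$.
This gives a common subsequence of length $T$.

For $r\in\mathcal R$, all $d$ times in the window are compatible.
The content $x[r]$ consists of their $d$ substrings together with, for type $(a,\ab)$, the symbols skipped at gap $r+d$.
The same is true of $y[r]$.
Thus we may replace these $d$ matched pairs with a longest common subsequence of $x[r]$ and $y[r]$.
Different elements of $\mathcal R$ have disjoint contents, so all of these replacements can be made together.
\end{IEEEproof}

The term $T$ explains the value of the threshold.
A parse of weight $\omega n$ of a string of length $n$ has $(1-\omega)n$ slots, of which $(1-2\omega)n$ are singles.
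If two parses with the same statistics are aligned at random, we expect at least $\Gamma(\omega)n$ compatible times, where
\begin{equation}
\Gamma(\omega)=1-\omega-\frac{(1-2\omega)^2}{2(1-\omega)}=2\omega^*-\frac{(\omega-\omega^*)^2}{1-\omega}.\label{eq:gamma}
\end{equation}
In Section~\ref{sec:upper}, we make this precise and choose $h$ so that $\omega$ is close to $\omega^*$.
The dependence on the rate comes from the sum over $\mathcal R$.

\section{An Inner Product Bound}
\label{sec:inner}
\subsection{Vectors from strings}
Two strings that each contain $d$ copies of $a$ have a common subsequence of length $d$.
The next lemma bounds the surplus from below by an inner product.
The dimension exceeds $d$ only by a logarithmic factor.

\begin{lemma}
\label{lem:feature}
Fix $a\in\two$ and $d=2^k$.
To each binary string $z$ with exactly $d$ copies of $a$, we can assign a vector $F(z)\in[0,1]^{d(k+2)}$ such that for all such strings $z$ and $\tilde z$,
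\begin{IEEEeqnarray}{rCl}
\LCS(z,\tilde z)&\ge&d+F(z)^TF(\tilde z),\label{eq:ip}\\
\one^TF(z)&\ge&\tfrac12\min(n_z,2d),\label{eq:size}
\end{IEEEeqnarray}
where $n_z$ is the number of copies of $\ab$ in $z$.
\end{lemma}
\begin{IEEEproof}
We use induction on $k$.
For $k=0$, let the two entries of $F(z)$ indicate whether $z$ begins with $\ab$ and whether it ends with $\ab$.
Both inequalities are immediate.

For $k\ge1$, write $z=z'z''$, where $z'$ ends with the $(d/2)$th copy of $a$.
Let
\begin{IEEEeqnarray*}{rCl}
\sigma&=&\min(\max(n_z/d-1,0),1),\\
F(z)&=&\bigl(\sigma\one,\ (1-\sigma)F(z'),\ (1-\sigma)F(z'')\bigr),
\end{IEEEeqnarray*}
where $\one$ has $d$ entries.
The dimension is $d+d(k+1)$.

Let $G=F(z')^TF(\tilde z')+F(z'')^TF(\tilde z'')$.
Matching the halves separately gives $\LCS(z,\tilde z)-d\ge G$.
Matching only $a$ or only $\ab$ gives $\LCS(z,\tilde z)-d\ge d\min(\sigma,\tilde\sigma)$.
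Average these bounds, with weight $\max(\sigma,\tilde\sigma)$ on the second:
\begin{IEEEeqnarray*}{rCl}
\LCS(z,\tilde z)-d&\ge&d\sigma\tilde\sigma+(1-\max(\sigma,\tilde\sigma))G\\
&\ge&d\sigma\tilde\sigma+(1-\sigma)(1-\tilde\sigma)G.
\end{IEEEeqnarray*}
The last expression is $F(z)^TF(\tilde z)$.

By induction, $\one^TF(z')+\one^TF(z'')$ is at least
\begin{equation*}
\tfrac12\min(n_{z'},d)+\tfrac12\min(n_{z''},d)\ge\tfrac12\min(n_z,d).
\end{equation*}
If $n_z\le d$, then $\sigma=0$ and \eqref{eq:size} follows.
Otherwise $\one^TF(z)\ge\sigma d+(1-\sigma)d/2=\frac12\min(n_z,2d)$.
\end{IEEEproof}

\subsection{Vectors from windows}
We will parse a long string in parts, so we need parses that can be concatenated.
For each string $z$, fix a proper $h$-parse of weight $W_h(z)$.
Let $b$ be its first single, or $b=0$ if it has none.
The \emph{padded string} is
\begin{equation*}
\hat z=(\bar bb)^h\,b\,z.
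\end{equation*}
We parse it as $h$ blocks of width one, then a single, and then the pieces of $z$.
This parse is proper: the added pieces end with $b$, and every single $\bar b$ in $z$ lies more than $h$ slots after the first single of $z$.
Each padded string begins with $h$ wild slots.
Consequently, the parse of a concatenation of padded strings is proper, and a window that has a type in one of the parts has the same type and content in the concatenation.

For each slot $r$ of $\hat z$, we define a vector $f(r)\in[0,1]^{4d(k+2)}$ with one group of coordinates for each of the four types.
If window $r$ has type $(a,b)$, delete all but the first $d$ copies of $a$ from its content, apply the map $F$ for the symbol $a$, and put the result in group $(a,b)$.
All other entries are zero.
If window $r$ does not exist in $\hat z$ or has no type, then $f(r)=0$.

\begin{lemma}
\label{lem:mass}
For every binary string $z$, the vectors of $\hat z$ satisfy
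\begin{equation*}
\sum_r\one^Tf(r)\ge\frac d{16}\bigl(W_h(z)-3h\bigr).
\end{equation*}
\end{lemma}
\begin{IEEEproof}
Let $\hat z$ have $N$ slots.
Its first single is in slot $h+1$.
Call a single a \emph{turn} if it differs from the preceding single, and let $\tau$ be the number of turns.

If a turn $\ab$ is in slot $t$, then the windows $t-h,\ldots,t-d-1$ have type $(a,\ab)$.
There are $h-d\ge h/2$ of them, and by \eqref{eq:size} each has $\one^Tf(r)\ge d/2$.
Thus the windows of types $(0,1)$ and $(1,0)$ contribute at least $dh\tau/4$.

Call slot $t$ \emph{deep} if $h+1+d\le t\le N-d+1$ and none of the slots $t-d+1,\ldots,t+d+h-1$ contains a turn.
All $d$ windows containing a deep slot have type $(a,a)$, where $a$ is the last single before that slot.
Call a block deep if all of its slots are deep.
Each turn excludes an interval of fewer than $2h$ slots, and the blocks that meet this interval have total width at most $4h$.
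The blocks excluded by the two ends have total width at most $3h+2d\le4h$.
The parse of $\hat z$ has weight $W_h(z)+h$, so the total width $V$ of the deep blocks satisfies
\begin{equation*}
V\ge W_h(z)-3h-4h\tau.
\end{equation*}

For a window $r$ of type $(a,a)$, let $n(r)$ count the copies of $\ab$ in its content.
Consider a deep block whose windows have type $(a,a)$.
Each $\ab$ in this block lies in $\hat z(p_a(t-1),p_a(t)]$ for one of its slots $t$, and hence in the contents of $d$ windows.
Summing over the windows of types $(0,0)$ and $(1,1)$ gives $\sum_rn(r)\ge dV$.
The symbols counted by $n(r)$ come from blocks that meet window $r$, so $n(r)\le d+2h\le9d$.
By \eqref{eq:size}, $\one^Tf(r)\ge n(r)/9$.
The total is therefore at least $dV/16+dh\tau/4$, which proves the claim.
\end{IEEEproof}

\section{The Upper Bound}
\label{sec:upper}
\subsection{Regular segments}
A small random shift makes two strings behave independently if their statistics do not vary along their length.

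\begin{definition}
A string $X$ of length $B$ over a finite alphabet $\Sigma$ is \emph{$\eta$-regular} if for every $b\le B$, the count of each letter in the prefix of length $b$ is within $\eta B$ of $b/B$ times its count in $X$.
\end{definition}

We use the following version of the regularity lemma of \cite{app}.
Its proof is in Appendix~A.

\newcommand{\regtext}{For every $0<\eta<1$ there is a finite set $\mathcal B$ of integers, each at least $1/\eta$, with the following property.
For every sufficiently long string over a finite alphabet, there is some $B\in\mathcal B$ such that, when the string is cut from the left into segments of length $B$, all but a fraction $2\eta$ of its positions lie in $\eta$-regular segments.}
\begin{lemma}
\label{lem:reg}
\regtext
\end{lemma}

For the rest of this section, $H\ge8$ is a power of two, $\ell=H^4$, and
\begin{equation*}
\Sigma=\{z^{(H)}:z\in\two^{H^3}\}.
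\end{equation*}
The elements of $\Sigma$ are called \emph{letters}.
A segment $X=X_1\cdots X_B\in\Sigma^B$ is also a binary string of length $\ell B$.
Regularity refers to its letters and $\LCS$ refers to its bits.
Let
\begin{equation*}
\omega_X(h)=\frac1{\ell B}\sum_{i=1}^BW_h(X_i).
\end{equation*}
The constants implied by $O(\cdot)$ in this section depend only on $H$.

\begin{lemma}
\label{lem:segment}
Let $0<\eta<1$ and $B\ge1/\eta$.
Let $X,Y\in\Sigma^B$ be $\eta$-regular and have the same letter counts.
If $\omega_X(H^2/2)\ge\omega^*$, then
\begin{equation*}
\frac{\LCS(X,Y)}{\ell B}\ge2\omega^*+\frac{2^{-17}}{\log H}-\frac5{H^2}-O(\sqrt\eta).
\end{equation*}
\end{lemma}
\begin{IEEEproof}
Let $h$ be the least integer with $\omega_X(h)\ge\omega^*$ and let $\omega=\omega_X(h)=\omega_Y(h)$.
A letter has at most $\ell/H$ runs.
By Lemma~\ref{lem:parse}, $\omega_X$ grows by at most $1/H$ at each step, starting from $\omega_X(0)=0$.
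Thus
\begin{equation*}
\omega^*\le\omega\le\omega^*+1/H,\qquad 2\le h\le H^2/2.
\end{equation*}
Let $d=2^k$ be as in Section~\ref{sec:parses}.

Pad every letter to obtain $\hat X$ and $\hat Y$.
This adds $(2h+1)B$ symbols to each string, so
\begin{equation}
\LCS(X,Y)\ge\LCS(\hat X,\hat Y)-(4h+2)B.\label{eq:pad}
\end{equation}
Both parses have $N=(1-\omega)\ell B+(h+1)B\le\ell B$ slots.
Both have the same number $P_a$ of singles $a$, and
\begin{equation*}
P=P_0+P_1=(1-2\omega)\ell B+B.
\end{equation*}
Each slot inherits a vector from its padded letter, which we call $f_X(r)$ or $f_Y(r)$.
The two sequences of vectors have the same average $\bar f$.
Let $f_Y(r)=0$ for $r>N$.

Suppose that $g$ assigns a number in $[0,1]$ to each slot of each padded letter, and let $\bar g$ be its average over $\hat Y$.
Consider an initial interval of slots of $\hat Y$ that contains exactly $b$ complete letters.
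Because $Y$ is regular and $\eta B\ge1$, the length of this interval is $bN/B+O(\eta B)$ and the sum of $g$ over it is $bN\bar g/B+O(\eta B)$.
Hence for every interval $J$ of slots of $\hat Y$,
\begin{equation}
\sum_{t\in J}g(t)=|J|\bar g+O(\eta B).\label{eq:uniform}
\end{equation}

Let $S=\lceil\sqrt\eta B\rceil$.
Choose $s\in[S]$ and $c\in[h]$ uniformly and independently.
Apply Lemma~\ref{lem:match} to $\hat X$ and $\hat Y$ with shift $s$ and
\begin{equation*}
\mathcal R=\{r\equiv c \bmod h: f_X(r)^Tf_Y(r+s)>0\}.
\end{equation*}
A positive inner product implies that the two windows have the same type.
By \eqref{eq:ip},
\begin{equation}
\LCS(\hat X,\hat Y)\ge\E[T]+\frac1h\sum_{r=1}^Nf_X(r)^T\E[f_Y(r+s)].\label{eq:two}
\end{equation}

We first bound $\E[T]$.
At least $N-S$ times have two slots.
By \eqref{eq:uniform}, a given single $a$ of $\hat X$ is paired with a single $\ab$ with probability at most $P_{\ab}/N+O(\sqrt\eta)$.
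Thus
\begin{IEEEeqnarray*}{rCl}
\E[T]&\ge&N-\frac{2P_0P_1}N-O(\sqrt\eta B)\\
&\ge&N-\frac{(P-B)^2}{2N}-B-O(\sqrt\eta B)\\
&\ge&\Gamma(\omega)\ell B-B-O(\sqrt\eta B).
\end{IEEEeqnarray*}
The second inequality uses $4P_0P_1\le P^2$ and $P\le N$, and the third uses $N\ge(1-\omega)\ell B$.
Because $\omega\le1/2$, \eqref{eq:gamma} gives $\Gamma(\omega)\ge2\omega^*-2/H^2$.

For $r\le N-S$, \eqref{eq:uniform} gives $\E[f_Y(r+s)]=\bar f+O(\sqrt\eta)$ in each coordinate.
Thus the second term of \eqref{eq:two} is at least $\frac Nh\bar f^T\bar f-O(\sqrt\eta B)$.
By Lemma~\ref{lem:mass},
\begin{equation*}
N\one^T\bar f\ge\frac d{16}(\omega\ell-3h)B\ge\frac{d\ell B}{64}.
\end{equation*}
The Cauchy-Schwarz inequality now gives
\begin{equation*}
\frac Nh\bar f^T\bar f\ge\frac{(N\one^T\bar f)^2}{hN\cdot4d(k+2)}\ge\frac{\ell B}{2^{16}(k+2)}\ge\frac{\ell B}{2^{17}\log H},
\end{equation*}
where we have used $N\le\ell B$, $h<4d$, and $2^{k+2}\le2h\le H^2$.
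Combining these estimates with \eqref{eq:pad} and $4h+3\le3\ell/H^2$ proves the lemma.
\end{IEEEproof}

\subsection{Choosing two codewords}
The rate of the code enters only now.
It lets us find two codewords with the same weights on short intervals, which limits the number of scales to $O(\log H)$.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:upper}]
Take $H$ large and then $\eta$ small, depending on $H$, so that the bound in Lemma~\ref{lem:segment} is at least
\begin{equation*}
\gamma=2\omega^*+2^{-18}/\log H.
\end{equation*}
We also require that $(1-4\eta)\gamma>2\omega^*+2^{-19}/\log H$ and that $|\Sigma|\log(B+1)/B\le1/H$ for all $B\ge1/\eta$.

Let $n$ be large and let $C\subseteq\two^n$ have rate at least $2\log H/H$.
From each $x\in C$, discard fewer than $H^3$ final symbols so that the length is a multiple of $H^3$.
Repeat each remaining symbol $H$ times and view the result as a string over $\Sigma$.
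Record the following data:
\begin{itemize}
\item the number of ones in each of its consecutive \emph{chunks} of $H^2$ bits,
\item a segment length $B\in\mathcal B$ given by Lemma~\ref{lem:reg},
\item the letter counts of each of its segments of length $B$.
\end{itemize}
There are at most $n/H$ chunks and each has $H+1$ possible weights.
Thus the number of possible records is at most $(H+1)^{n/H}|\mathcal B|2^{n/H}$, which is less than $|C|$.
Let $x$ and $y$ be distinct codewords with the same record.

Let $X$ and $Y$ be corresponding segments that are both regular.
If $\omega_X(H^2/2)\ge\omega^*$, then Lemma~\ref{lem:segment} gives $\LCS(X,Y)\ge\gamma\ell B$.
Suppose instead that $\omega_X(H^2/2)<\omega^*$.
A letter can be parsed one chunk at a time.
By the second part of Lemma~\ref{lem:parse}, the minority symbols of the chunks of $X$ therefore number fewer than $\omega^*\ell B$ in total.
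Corresponding chunks of $X$ and $Y$ have the same weight, so matching their majority symbols gives
\begin{equation*}
\LCS(X,Y)\ge(1-\omega^*)\ell B\ge\gamma\ell B.
\end{equation*}

Such pairs of segments cover all but a fraction $4\eta$ of the positions.
By Lemma~\ref{lem:stretch},
\begin{equation*}
\LCS(x,y)\ge(1-4\eta)\gamma(n-H^3).
\end{equation*}
For $\delta=\delta^*-2^{-19}/\log H$ and large $n$, this exceeds $n-\lfloor\delta n\rfloor$.
Thus $C$ does not correct $\lfloor\delta n\rfloor$ deletions.
\end{IEEEproof}

\section{The Lower Bound}
\label{sec:lower}
We will replace each symbol of a $K$-ary code by a binary string whose scales of oscillation depend on that symbol.
To lose only $O(1/K)$ in the fraction of deletions, we need a $K$-ary code whose common subsequences have relative length $O(1/K)$.
A random $K$-ary code achieves only $O(1/\sqrt K)$, so we first construct a better one.
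Throughout this section $K$ is sufficiently large.
We identify $[K]$ with $\Z_K$ and write $u+\Delta$ for the result of adding $\Delta$ to every symbol of $u$ modulo $K$.

\subsection{The outer codes}
A \emph{chain} between strings $u$ and $v$ is a set of pairs $(i,j)$ with $u_i=v_j$ that is totally ordered in the coordinatewise order.
Unlike a common subsequence, a chain may use a position more than once.
Let $\ch(u,v)$ be the largest size of a chain.
The next lemma is a form of the classical first moment bound for common subsequences \cite{cs}.
Its proof is in Appendix~A.

\newcommand{\chaintext}{Let $u$ and $v$ be independent uniformly random strings of lengths $p,p'\ge1$ over an alphabet of size $Q\ge64$.
If
\begin{equation*}
m\ge64\left(\sqrt{pp'/Q}+(p+p')/Q\right),
\end{equation*}
then $\Pr[\ch(u,v)\ge m]\le2^{-m}$.}
\begin{lemma}
\label{lem:chain}
\chaintext
\end{lemma}

We will use the following decomposition twice.
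Suppose that two strings are each concatenations of $n$ inner words.
Group the matched pairs of a common subsequence according to the indices $(i,j)$ of the two inner words involved, and call each nonempty group a \emph{box}.
The index pairs of the boxes are totally ordered, so there are fewer than $2n$ boxes.
In each string, different boxes span disjoint substrings.

\begin{lemma}
\label{lem:kary}
Let $M=4^K$.
For all sufficiently large $n$, there is a set of at least $2^{n/K}$ strings in $\Z_K^{nM}$ such that any two distinct members $U,U'$ and any $\Delta\in\Z_K$ satisfy
\begin{equation*}
\LCS(U,U'+\Delta)\le10^5\,nM/K.
\end{equation*}
\end{lemma}
\begin{IEEEproof}
First choose $\lceil2^{n/K}\rceil$ independent uniformly random strings of length $n$ over $[K]^2$.
Write each as $(s,t)$ with $s,t\in[K]^n$.
By Lemma~\ref{lem:chain}, two of them satisfy
\begin{IEEEeqnarray}{rCl}
\ch((s,t),(s',t'))&\le&200n/K,\label{eq:o1}\\
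\ch(s,s'+e)&\le&200n/\sqrt K\quad\text{for all }e\in\Z_K\label{eq:o2}
\end{IEEEeqnarray}
except with probability at most $(K+1)2^{-200n/K}$.
For large $n$, we can fix a choice in which every pair satisfies both conditions.

Next, for each $(\sigma,\tau)\in[K]^2$, choose an independent uniformly random string over $\Z_K$ of length $M/2^\sigma$.
Repeat each of its symbols $2^\sigma$ times to obtain a word $\beta_{\sigma,\tau}$ of length $M$.
Apply Lemma~\ref{lem:chain} to every pair of substrings of two different random strings, with every $\Delta$ added to the second.
There are at most $K^5M^4<2^{20K}$ cases.
Thus we can fix a choice in which every such pair, with lengths $p$ and $p'$, has largest chain of size at most
\begin{equation}
64\left(\sqrt{pp'/K}+(p+p')/K\right)+20K.\label{eq:mid}
\end{equation}

Let $(\sigma,\tau)\ne(\sigma',\tau')$, and let $u$ and $v$ be substrings of $\beta_{\sigma,\tau}$ and $\beta_{\sigma',\tau'}+\Delta$.
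We claim that
\begin{equation}
\LCS(u,v)\le\frac{64(|u|+|v|)+M}K+\frac{64M}{\sqrt{K2^{|\sigma-\sigma'|}}}.\label{eq:span}
\end{equation}
By symmetry, assume that $\sigma\le\sigma'$.
The string $u$ comes from $p\le\min(M/2^\sigma,|u|/2^\sigma+2)$ random symbols, and $v$ comes from $p'\le\min(M/2^{\sigma'},|v|/2^{\sigma'}+2)$ random symbols.
Keeping every $2^\sigma$th matched pair of a common subsequence gives a chain between the underlying substrings.
Thus $\LCS(u,v)$ is at most $2^\sigma$ times \eqref{eq:mid}.
This implies \eqref{eq:span} because $(20K+256/K)2^K\le M/K$.

Finally, replace each symbol $(\sigma,\tau)$ of each string $(s,t)$ by $\beta_{\sigma,\tau}$.
Split a common subsequence of $U$ and $U'+\Delta$ into boxes.
By \eqref{eq:o1}, at most $200n/K$ boxes have $(\sigma,\tau)=(\sigma',\tau')$, and each contains at most $M$ pairs.
Apply \eqref{eq:span} to all other boxes.
By \eqref{eq:o2}, each integer value $e$ of $\sigma-\sigma'$ occurs in at most $200n/\sqrt K$ boxes.
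The total length is at most
\begin{equation*}
\frac{nM}K\Bigl(200+128+2+64\cdot200\sum_{e\in\Z}2^{-|e|/2}\Bigr)\le\frac{10^5nM}K.
\end{equation*}
For $K>10^5$, this bound also shows that the strings are distinct.
\end{IEEEproof}

\subsection{The inner code}
Let $b=\lceil\omega^*K\rceil$ and $\nu=b/K$, so $1/4<\omega^*\le\nu\le1/2$.
For $j\in[K]$ and $a\in\two$, define
\begin{IEEEeqnarray*}{rCl}
Z_{j,a}&=&\left(a^{(K-b)2^{K-j}}\,\ab^{\,b2^{K-j}}\right)^{4^j},\\
g_j&=&(Z_{j,0}Z_{j,1})^{K2^{K-j}},
\end{IEEEeqnarray*}
where powers denote concatenation.
Each \emph{zone} $Z_{j,a}$ has length $K2^{K+j}$, and each $g_j$ has length $L=2K^24^K$.
These are the dirty words of \cite{bgh}, except that consecutive scales differ by a factor of two instead of a factor that grows as $\epsilon\to0$.
The words with nearby indices are then not well separated, but the error decays geometrically.

\begin{lemma}
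\label{lem:dirty}
If substrings $u$ of $g_j$ and $v$ of $g_{j'}$ have a common subsequence of length $m$, then
\begin{equation*}
m\le\nu(|u|+|v|)+16\cdot2^{-|j-j'|}m+2L/K.
\end{equation*}
\end{lemma}
\begin{IEEEproof}
By symmetry, assume that $e=j-j'\ge0$.
The zones of $g_j$ have period $P=K2^{K-j}$, and $g_{j'}$ has period $P'=2K2^{K+j'}\ge2P$.

Consider the $m_1$ matched pairs that use one zone $Z_{j,a}$ of $g_j$.
Let them span $u_1$ in $u$ and $v_1$ in $v$.
Group them according to the run of $v_1$ that they use.
Suppose that a group has $k$ pairs and spans $t$ symbols of $u_1$.
If its symbol is $\ab$, then $k\le\nu t+P$.
If its symbol is $a$, then $k\le(1-\nu)t+P$, so
\begin{equation*}
k=\frac{\nu}{1-\nu}k+\frac{1-2\nu}{1-\nu}k\le\nu t+P+\frac{1-2\nu}{1-\nu}k.
\end{equation*}
Because $\nu\ge\omega^*$, we have $(1-2\nu)/(1-\nu)\le2\omega^*\le2\nu\le1$.
The string $v_1$ has at most $|v_1|/2+P'$ copies of $a$.
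Every run of $g_{j'}$ has length at least $2^eP/4$, so $v_1$ has at most $4|v_1|/(2^eP)+2$ runs.
Summing over the groups gives
\begin{equation*}
m_1\le\nu(|u_1|+|v_1|)+4\cdot2^{-e}|v_1|+2P'.
\end{equation*}

The string $u$ meets at most $2|u|/(2^eP')+2$ zones.
Summing over them gives
\begin{equation*}
m\le(\nu+4\cdot2^{-e})(|u|+|v|)+4P',
\end{equation*}
and $4P'\le2L/K$.
If $|u|+|v|\le4m$, this proves the claim.
Otherwise $m\le\nu(|u|+|v|)$ because $\nu>1/4$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:lower}]
Replace each symbol $j$ in the code of Lemma~\ref{lem:kary} by $g_j$.
The resulting binary strings have length $N=nML$.

Consider a common subsequence of the encodings of distinct strings $U$ and $U'$.
Let $m_e$ be the number of its pairs that join a word $g_j$ in the first to a word $g_{j'}$ in the second with $j-j'=e$.
The same pairs of positions form a common subsequence of $U^{(L)}$ and $(U'+e)^{(L)}$.
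By Lemmas~\ref{lem:stretch} and~\ref{lem:kary}, $m_e\le10^5N/K$.

There are fewer than $2nM$ boxes.
Applying Lemma~\ref{lem:dirty} to each of them bounds the length of the common subsequence by
\begin{equation*}
2\nu N+16\sum_{e\in\Z}2^{-|e|}m_e+\frac{4N}K<\left(2\omega^*+\frac{5\cdot10^6}K\right)N.
\end{equation*}
Thus the encodings are distinct and correct a fraction $\delta^*-5\cdot10^6/K$ of deletions.
The rate is at least
\begin{equation*}
\frac1{KML}=\frac1{2K^316^K}\ge2^{-5K}.
\end{equation*}
\end{IEEEproof}

\section{Conclusion}
We have determined the behavior of binary deletion codes of low rate up to the constant in the exponent.
Replacing balanced substrings by wildcards produces common subsequences of relative length $2-\sqrt2$.
Oscillations on a shared scale add $\Omega(1/\log(1/\rho))$ for every code of rate $\rho$.
A code that spreads its oscillations evenly over the available scales, and chooses those scales with a sufficiently good outer code, matches this order.

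Some questions remain open.
Our constants $c_1$ and $c_2$ are far apart, and we do not know whether $\epsilon\log R(\delta^*-\epsilon)$ has a limit.
Over an alphabet of size $q\ge3$, the codes of \cite{bgh} correct any fraction of deletions below $1-2/(q+\sqrt q)$.
Our matching lemma relies on there being only two modes, and we have not shown that this fraction is optimal.

\appendices
\section{Proofs}

\newtheorem*{LR}{Lemma \ref{lem:reg}}
\newtheorem*{LC}{Lemma \ref{lem:chain}}

\begin{LR}
\regtext
\end{LR}
\begin{IEEEproof}
Let $Q=\lceil2/\eta\rceil$, $J=\lceil4/\eta^4\rceil$, and $\mathcal B=\{Q,Q^2,\ldots,Q^J\}$.
Truncate the string so that its length is a multiple of $Q^J$.
For a long string, this removes at most a fraction $\eta$ of the positions.

Choose a position uniformly at random, and let $V_j$ be the vector of letter frequencies of the segment of length $Q^j$ that contains it.
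The conditional expectation of $V_{j-1}$ given this segment is $V_j$.
Thus
\begin{equation*}
\sum_{j=1}^J\E\|V_{j-1}-V_j\|_2^2=\E\|V_0\|_2^2-\E\|V_J\|_2^2\le1,
\end{equation*}
and for some $j$ we have $\E\|V_{j-1}-V_j\|_2\le J^{-1/2}\le\eta^2/2$.
Let $B=Q^j$.

By Markov's inequality, in all but a fraction $\eta$ of the segments of length $B$, the average of $\|V_{j-1}-V_j\|_2$ over the $Q$ subsegments is at most $\eta/2$.
A prefix of such a segment consists of complete subsegments and fewer than $B/Q$ further letters.
Each of its letter counts therefore differs from the proportional value by at most $\eta B/2+B/Q\le\eta B$.
\end{IEEEproof}

\begin{LC}
\chaintext
\end{LC}
\begin{IEEEproof}
We may round $m$ up to an integer.
A totally ordered set of $m$ pairs is determined by the multiset of its first coordinates and the multiset of its second coordinates.
Thus there are at most $\binom{p+m}m\binom{p'+m}m$ such sets.
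When the pairs are listed in order, each uses a position of $u$ or of $v$ that no earlier pair uses.
Consequently, a given set is a chain with probability $Q^{-m}$.
The probability that there is a chain of size $m$ is at most
\begin{IEEEeqnarray*}{Cl}
&\left(\frac{e^2(p+m)(p'+m)}{Qm^2}\right)^m\\
=&\left(e^2\left(\frac{pp'}{Qm^2}+\frac{p+p'}{Qm}+\frac1Q\right)\right)^m
\le\left(\frac{3e^2}{64}\right)^m\le2^{-m}.
\end{IEEEeqnarray*}
\end{IEEEproof}

\end{document}
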